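\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{janis}{Janiszewski's theorem}

\newcommand{\fol}{\mathcal F}
\newcommand{\fn}{\widetilde{\mathcal F}}
\newcommand{\mi}{\widetilde M}
\newcommand{\oo}{\mathcal O}
\newcommand{\oh}{\widehat{\mathcal O}}
\newcommand{\si}{S^2_\infty}
\newcommand{\pin}{\partial_\infty}
\newcommand{\wwp}{\widetilde\Phi}
\newcommand{\R}{\mathbf R}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{Quasigeodesic flows, short crosscuts and\\ continuous extension of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
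\maketitle

\begin{abstract}
Let $\fol$ be a Reebless foliation of a closed aspherical $3$-manifold with
negatively curved fundamental group, transverse to a quasigeodesic flow. We
prove that the leaves of $\fol$ in the universal cover extend continuously to
the sphere at infinity. This gives a short proof of Fenley's theorem on
foliations almost transverse to quasigeodesic pseudo-Anosov flows. Stable and
unstable foliations, universal circles and the ideal boundary of the orbit
space play no role. The main tools are H\"older's inequality and Janiszewski's
theorem from plane topology.
\end{abstract}

\section{Introduction}

Let $M$ be a closed, irreducible $3$-manifold whose fundamental group is
infinite and negatively curved in the sense of Gromov. Its universal cover
$\mi$ is compactified by a sphere $\si$ \cite{BM}. Let $\fol$ be a Reebless
foliation of $M$ and let $\fn$ be its lift to $\mi$. For a suitable metric,
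each leaf $F$ of $\fn$ is a hyperbolic plane \cite{Can}, and so has a circle at
infinity $\pin F$. One says that $\fol$ has the \emph{continuous extension
property} if, for every such $F$, the inclusion $F\to\mi$ extends to a
continuous map
\[
\Psi\colon F\cup\pin F\ \longrightarrow\ \mi\cup\si .
\]
The purpose of this article is to give a simple proof of the following result.

\begin{maintheorem}[Fenley \cite{Fe09}]
Let $M$ be a closed atoroidal $3$-manifold, and let $\Phi_1$ be a quasigeodesic
pseudo-Anosov flow on $M$ with at least one singular orbit. Then $\pi_1(M)$ is
negatively curved, and every foliation $\fol$ almost transverse to $\Phi_1$ has
the continuous extension property. In particular each leaf of $\fn$ has locally
connected limit set. The foliations almost transverse to $\Phi_1$ form an open
set in the Hirsch topology.
\end{maintheorem}

The proof becomes simpler when the pseudo-Anosov structure is discarded. We
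obtain the main theorem from a more general statement, which to our knowledge
is new.

\begin{theoremA}
Let $M$ be a closed, irreducible $3$-manifold with infinite, negatively curved
fundamental group. Every Reebless foliation of $M$ which is transverse to a
quasigeodesic flow has the continuous extension property.
\end{theoremA}

The flow enters only through the next result. Diameters are measured in a
metric on the compact space $\mi\cup\si$. If $M$ is hyperbolic, the reader may
think of the Euclidean metric of the ball model.

\begin{theoremB}
Under the hypotheses of theorem A, let $F$ be a leaf of $\fn$ and let
$\delta>0$. Then $F$ is the union of finitely many connected sets of diameter
at most $\delta$.
\end{theoremB}

Section 2 discusses earlier work and outlines the argument. Section 3 collects
the standard facts that we need. In section 4 we project a leaf to the orbit
space and prove theorem B. Section 5 contains an estimate for geodesic rays in
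a leaf. Theorem A and the main theorem are proved in section 6, and section 7
comments on foliations with no given transverse flow.

\section{Earlier work and strategy of the proof}

Cannon and Thurston \cite{CT} established the continuous extension property for
fibrations over the circle. Fenley treated certain finite depth foliations in
\cite{Fe99} and proved the main theorem in \cite{Fe09}. He studies the singular
foliations which the stable and unstable foliations induce on a leaf $F$. He
determines the frontier of the projection of $F$ to the orbit space, shows that
stable and unstable rays in $F$ have ideal points, and shows that these points
are dense in $\pin F$. Continuity is then checked by a long analysis of cases.

Recently Fenley, Landry and Taylor \cite{FLT} replaced the analysis of cases by
a short argument. It takes as input the three structural results just mentioned
\cite[4.1, 5.5, 6.3]{Fe09}, the ideal boundary of the orbit space \cite{Fe12},
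its continuous map to $\si$ \cite{Fr,Fe16}, and its structure as a universal
circle \cite{LMT}. They also show that this one map organizes all the leafwise
extensions, and that the extensions are uniformly finite-to-one. We do not
reprove these refinements.

Our proof uses none of those inputs. It has two independent halves. The first is
theorem B. A leaf $F$ is identified with an open subset $\Omega$ of the orbit
space $\oo$, which is a plane, and the inclusion of $F$ extends to a continuous
map $E\colon\oo\to\mi\cup\si$. It is easy to cover $\oo$ by finitely many
connected sets with small image. The difficulty is that $\partial\Omega$ might
cut one of these sets into infinitely many pieces. We show that every point of
$\partial\Omega$ is joined to infinity by a connected subset of
$\partial\Omega$ on which $E$ is constant. Janiszewski's theorem then allows us
to reconnect the pieces inside $\Omega$ while keeping their image small.

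The second half holds for any Reebless foliation. By H\"older's inequality, most
geodesic rays of $F$ issuing from a distant point are short in $\mi\cup\si$. So
each point of $\pin F$ is cut off by short crosscuts. By theorem B, the region
behind such a crosscut is small.

Several ideas are borrowed. The pairing of short crosscuts with Janiszewski's
theorem is modelled on the classical proof of Carath\'eodory's continuity
theorem for conformal maps \cite[Chapter 2]{Po}, and the conclusion of theorem B
is Sierpi\'nski's property S. The estimate in section 5 is a form of
Strichartz's argument that functions with gradient in $L^p$ have radial limits
\cite{St}, \cite[\S5.2]{Pa}. Lemma \ref{cover} is close to a finiteness
statement of Frankel \cite[\S2]{Fr}. On the closure of $\Omega$, the map $E$
appears in \cite{FLT}. Proposition \ref{frontier} is a weak substitute for
\cite[4.1]{Fe09}, and resembles Calegari's theorem that the level sets of the
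endpoint maps have unbounded components \cite{Cal06}. Its proof zooms in with
covering translations, a device used throughout \cite{Fe09}.

\section{Preliminaries: foliations and quasigeodesic flows}

As in \cite{Fe09}, manifolds are connected and orientable. (Passing to a double
cover does not affect the continuous extension property.) Foliations have
smooth leaves and continuous tangent planes, and flows have $C^1$ orbits with a
continuous, nowhere zero tangent field.

Until the end of the proof of theorem A we assume its hypotheses, and we call
the flow $\Phi$. Put $\Gamma=\pi_1(M)$ and $X=\mi\cup\si$. Note that $\mi$ is
contractible. Fix a point $o\in\mi$ and a compact set $K\subset\mi$ whose
translates cover $\mi$.

\subsection*{Leaves}

By Candel's theorem \cite{Can}, $M$ has a continuous Riemannian metric in which
all leaves have curvature $-1$. Let $d$ be the distance in $\mi$ and $d_F$ the
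distance in a leaf $F$ of $\fn$, so that $d\le d_F$. Since $\fol$ is Reebless,
Novikov's theorem \cite{No,CC} shows that each leaf of $\fn$ is a properly
embedded plane which separates $\mi$ into two components and meets each
transversal at most once. We record two consequences of the existence of
foliation boxes.

\begin{itemize}
\item[(F1)] There is $a>0$ such that $\area(F\cap gK)\le a$ for all leaves $F$
of $\fn$ and all $g\in\Gamma$. Indeed, $K$ is covered by finitely many compact
boxes, and a leaf meets each box in at most one plaque.

\item[(F2)] If $x_k\to x$ in $\mi$ and $y$ is in the leaf of $x$, then there are
points $y_k$ in the leaf of $x_k$, at bounded leafwise distance from $x_k$, with
$y_k\to y$. To see this, follow a finite chain of boxes from $x$ to $y$.
\end{itemize}

\subsection*{The metric on the compactification}

Put
\[
w(x)=e^{-\varepsilon d(o,x)},
\]
and let $\rho$ be the path metric on $\mi$ with length element $w\,ds$. For
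small $\varepsilon>0$, the completion of $(\mi,\rho)$ is the compact space $X$
with its usual topology; see \cite[Chapter 11]{CDP} or \cite[Chapter 4]{BHK}.
Fix such an $\varepsilon$. The symbol $\diam$ always refers to $\rho$, while
balls in $\mi$ refer to $d$. A set of bounded $d$-diameter containing a point
$x$ has $\diam=O(w(x))$.

\subsection*{The flow}

Let $\wwp$ be the lift of $\Phi$ to $\mi$. That $\Phi$ is \emph{quasigeodesic}
means that there is $\kappa\ge1$ with
\[
d(x,\wwp_t(x))\ \ge\ |t|/\kappa-\kappa
\qquad\text{for all } x\in\mi,\ t\in\R .
\]
Each orbit then has two distinct ideal points
$\eta_\pm(x)=\lim_{t\to\pm\infty}\wwp_t(x)$ in $\si$. Let $\oo$ be the orbit
space of $\wwp$ and $\Theta\colon\mi\to\oo$ the projection, which is an open
map. The next lemma is well known \cite{Cal06,FM,Fr}.

\begin{lemma}\label{flow}
\begin{itemize}
\item[(a)] Setting $\wwp_{\pm\infty}=\eta_\pm$ extends $\wwp$ to a continuous
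map $\mi\times[-\infty,\infty]\to X$.
\item[(b)] For each $\delta>0$, every orbit which misses a large enough ball
about $o$ has diameter less than $\delta$.
\item[(c)] $\oo$ is homeomorphic to $\R^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The segment $\wwp_{[n,n+1]}(x)$ has diameter $O(w(\wwp_n(x)))$. The series
$\sum_{n\in\mathbf Z}w(\wwp_n(x))$ converges uniformly for $x$ in a compact set,
which gives (a). If $x$ is a point of its orbit closest to $o$, then
\[
d(o,\wwp_n(x))\ \ge\ \max\{\,d(o,x),\ \tfrac12(|n|/\kappa-\kappa)\,\}.
\]
So the sum of the series tends to $0$ as $d(o,x)\to\infty$, which gives (b).
Finally, the action of $\R$ on $\mi$ is free and proper, and small discs in
leaves of $\fn$ are local cross sections. Hence $\oo$ is a Hausdorff surface and
$\Theta$ is a bundle with fiber $\R$. Thus $\oo$ is contractible, and so it is a
plane.
\end{proof}

\section{A leaf seen in the orbit space}

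Fix a leaf $F$ of $\fn$. Orbits are transversals, so $\Theta$ maps $F$
homeomorphically onto a connected open set $\Omega\subset\oo$. Write
$\partial\Omega$ for its frontier in $\oo$.

Name the components $F^-,F^+$ of $\mi-F$ so that the flow crosses $F$ from $F^-$
to $F^+$. For $x\in\mi$ put
\[
\tau(x)=\sup\{t : \wwp_t(x)\in F^-\}\ \in\ [-\infty,\infty].
\]
For real $t$, we have $\tau(x)>t$ exactly when $\wwp_t(x)\in F^-$, and
$\tau(x)<t$ exactly when $\wwp_t(x)\in F^+$. So $\tau$ is continuous. The point
$\wwp_{\tau(x)}(x)$ depends only on the orbit of $x$, and by lemma
\ref{flow}(a) we obtain a continuous map
\[
E\colon\oo\to X,\qquad E(\Theta(x))=\wwp_{\tau(x)}(x).
\]
If $\gamma\in\Omega$, then $E(\gamma)$ is the point where the orbit $\gamma$
meets $F$. Otherwise $E(\gamma)$ is one of the two ideal points of $\gamma$.

We first prove the analogue of theorem B for the whole orbit space.

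\begin{lemma}\label{cover}
For each $\delta>0$, the plane $\oo$ is a finite union of connected sets $G_i$
with $\diam E(G_i)\le7\delta$.
\end{lemma}

\begin{proof}
Take a closed ball $B$ about $o$, of radius $R$ so large that
$e^{-\varepsilon R}/\varepsilon<\delta$ and that orbits missing the interior of
$B$ have diameter less than $\delta$. Cover the compact set $\Theta(B)$ by
finitely many connected open sets $N_i$ with $\diam E(N_i)<\delta$.

Suppose that $\Theta(x)\notin\Theta(B)$. Follow a geodesic of $\mi$ from $x$
towards $o$, stopping at the first point whose orbit meets $B$. Call this
segment $\alpha$. No orbit through $\alpha$ meets the interior of $B$.
Consequently $\alpha$ has $\rho$-length at most
$\int_R^\infty e^{-\varepsilon t}\,dt<\delta$, and each $y\in\alpha$ is within
$\rho$-distance $\delta$ of $E(\Theta(y))$. So $\Theta(\alpha)$ is a path from
$\Theta(x)$ to some $N_i$, and its image under $E$ has diameter at most
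$3\delta$. Let $G_i$ be the union of $N_i$ and all such paths ending in $N_i$.
\end{proof}

To pass from $\oo$ to $\Omega$ we need some information about $\partial\Omega$.
It will come from the following lemma.

\begin{lemma}\label{nonconstant}
Neither $\eta_+$ nor $\eta_-$ is constant on any leaf of $\fn$.
\end{lemma}

\begin{proof}
By symmetry we consider only $\eta_+$. Let $\Lambda\subset\mi$ be the union of
the leaves on which $\eta_+$ is constant. It is $\Gamma$-invariant, and it is
closed by (F2) and the continuity of $\eta_+$. The restriction of $\eta_+$ to
$\Lambda$ is locally constant, because every leaf passing near a point $x$ meets
the orbit of $x$. Hence $\eta_+(\Lambda\cap K)$ is finite.

Suppose that $\eta_+$ takes the constant value $b$ on a leaf $L$. If $gK$ meets
$L$, then $g^{-1}b$ belongs to the finite set $\eta_+(\Lambda\cap K)$. So all
such $g$ lie in finitely many cosets $Hg_1,\dots,Hg_m$ of the stabilizer $H$ of
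$b$. In a negatively curved group, the stabilizer of an ideal point is finite
or contains an undistorted infinite cyclic subgroup of finite index
\cite[Chapter 8]{GH}. Therefore only $O(R)$ of the sets $gK$ meet both $L$ and
the ball of radius $R$ about $o$. By (F1), the part of $L$ in this ball has area
$O(R)$. But it contains a hyperbolic disc of radius $R-d(o,L)$, whose area grows
exponentially in $R$. This is a contradiction.
\end{proof}

Let $\oh=\oo\cup\{\infty\}$ be the one point compactification of $\oo$. It is a
$2$-sphere.

\begin{proposition}\label{frontier}
Each $\gamma\in\partial\Omega$ lies in a compact connected set
$Z\subset\partial\Omega\cup\{\infty\}$ such that $\infty\in Z$ and $E$ is
constant on $Z-\{\infty\}$.
\end{proposition}

\begin{proof}
Since $\gamma\notin\Omega$, the point $p=E(\gamma)$ is in $\si$. Choose
$x_k\in F$ with $\Theta(x_k)\to\gamma$. Then $x_k=E(\Theta(x_k))\to p$, so
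$r_k=\frac12d(o,x_k)\to\infty$. Let $D_k\subset F$ be the closed disc of
$d_F$-radius $r_k$ about $x_k$. On $D_k$ we have $w\le e^{-\varepsilon r_k}$.
Hence $\diam D_k\le2r_ke^{-\varepsilon r_k}$, and the discs $D_k$ converge to
$p$ in $X$.

After passing to a subsequence, the compact connected sets $\Theta(D_k)$
converge in the Hausdorff topology of $\oh$ to a compact connected set $Z$
containing $\gamma$. Every point of $Z-\{\infty\}$ is in the closure of
$\Omega$, and is mapped to $p$ by the continuous map $E$. Since $p\notin F$,
such a point is in $\partial\Omega$. It remains to prove that $\infty\in Z$.

Suppose not. Then for large $k$ the sets $\Theta(D_k)$ lie in a fixed compact
subset of $\oo$. So there is a compact set $C\subset\mi$ which meets every orbit
through these $D_k$. Pass to a subsequence and choose $g_k\in\Gamma$ so that
$g_kx_k$ converges to a point $x\in\mi$. The sets $g_kC$ have bounded
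$d$-diameter, and they leave every compact set because $d(x_k,C)\to\infty$. So
we may assume that they converge to a single point $b\in\si$.

Let $L$ be the leaf through $x$, and let $y\in L$. By (F2), and since
$r_k\to\infty$, for large $k$ there are $y_k\in g_kD_k$ with $y_k\to y$. Choose
$t_k$ with $\wwp_{t_k}(y_k)\in g_kC$, and let $t\in[-\infty,\infty]$ be an
accumulation point of the $t_k$. Lemma \ref{flow}(a) gives $\wwp_t(y)=b$. Thus
$t=\pm\infty$, and $b$ is an ideal point of the orbit of $y$.

It follows that $L$ is covered by the disjoint closed sets $\eta_+^{-1}(b)$ and
$\eta_-^{-1}(b)$. As $L$ is connected, it is contained in one of them. This
contradicts lemma \ref{nonconstant}.
\end{proof}

We now use a classical fact of plane topology \cite[\S1.1]{Po}.

\begin{janis}
Let $A_1,A_2$ be compact subsets of the $2$-sphere with $A_1\cap A_2$ connected.
If two points outside $A_1\cup A_2$ are separated neither by $A_1$ nor by $A_2$,
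then they are not separated by $A_1\cup A_2$.
\end{janis}

\begin{proof}[Proof of theorem B]
Let $G$ be one of the sets given by lemma \ref{cover}, and let $W$ be the open
$\delta$-neighborhood of $E(G)$ in $(X,\rho)$. Then $\diam W\le9\delta$. We claim
that $E(G\cap\Omega)$ is contained in a single component of $F\cap W$. The
finitely many sets $E(G\cap\Omega)$ cover $F$ and $\delta$ is arbitrary, so the
claim implies the theorem.

Consider the compact sets
\[
A_1=\partial\Omega\cup\{\infty\},\qquad A_2=\oh-E^{-1}(W).
\]
Both contain $\infty$. If $\gamma\neq\infty$ is in $A_1\cap A_2$, then the set
$Z$ of proposition \ref{frontier} lies in $A_1\cap A_2$ and joins $\gamma$ to
$\infty$. Hence $A_1\cap A_2$ is connected.

Take two points of $G\cap\Omega$. They are not separated by $A_1$, which misses
the connected set $\Omega$. They are not separated by $A_2$, which misses the
connected set $G$. By Janiszewski's theorem they are joined by a path in
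$\oh-(A_1\cup A_2)$. This path starts in $\Omega$ and avoids $\partial\Omega$,
so it stays in $\Omega$. Its image under $E$ is therefore a path in $F\cap W$.
This proves the claim.
\end{proof}

\section{Geodesic rays in a leaf}

The flow is not used in this section. Let $F$ be a leaf of $\fn$. For $y\in F$
and a unit vector $\theta$ tangent to $F$ at $y$, let
\[
\ell(y,\theta)=\int_0^\infty w(\exp_y(t\theta))\,dt
\]
be the $\rho$-length of the geodesic ray of $F$ in the direction $\theta$.

\begin{proposition}\label{rays}
The integral $I(y)=\int_0^{2\pi}\ell(y,\theta)\,d\theta$ tends to $0$ as $y$
leaves compact subsets of $F$.
\end{proposition}

\begin{proof}
The group $\Gamma$ has at most exponential growth. So by (F1) there is $p>2$
with
\[
\int_Fw^p\,dA\ \le\ a\sum_{g\in\Gamma}\ \max_{gK}w^p\ <\ \infty .
\]
Let $q$ be the conjugate exponent, so that $1<q<2$. In polar coordinates about
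$y$ we have $dA=\sinh t\,dt\,d\theta$. Hence
\[
I(y)=\int_Fw\,k_y\,dA,\qquad\text{where}\quad k_y(x)=\frac1{\sinh d_F(x,y)} .
\]
The norm $N=\|k_y\|_{L^q(F)}$ does not depend on $y$, and it is finite:
\[
N^q=2\pi\int_0^\infty(\sinh t)^{1-q}\,dt<\infty,
\qquad\text{since } 0<q-1<1 .
\]
Let $D\subset F$ be a closed disc and $y\notin D$. Using $w\le1$ on $D$ and
H\"older's inequality on $F-D$, we get
\[
I(y)\ \le\ \frac{\area(D)}{\sinh d_F(y,D)}\ +\ N\,\|w\|_{L^p(F-D)} .
\]
The second term is as small as we like if $D$ is large. For fixed $D$, the first
term tends to $0$ as $y$ leaves compact sets.
\end{proof}

\section{Extending the leaves to infinity}

\begin{proof}[Proof of theorem A]
Let $F$ be a leaf of $\fn$, let $v\in\pin F$ and let $\delta>0$. We will find a
neighborhood of $v$ in $F\cup\pin F$ whose intersection with $F$ has diameter at
most $4\delta$.

By theorem B, $F$ is the union of nonempty connected sets $S_1,\dots,S_m$ of
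diameter at most $\delta$. Pick $z_i\in S_i$ for each $i$. Let $r$ be a geodesic
ray of $F$ ending at $v$. For $y\in r$, the geodesic perpendicular to $r$ at $y$
bounds a closed half plane $P_y$ with $v$ in its ideal boundary. Choose $y$ so
far along $r$ that $P_y$ contains none of the $z_i$ and, by proposition
\ref{rays}, so that $I(y)<\pi\delta/4$.

The directions at $y$ making an angle between $\pi/4$ and $\pi/2$ with the
direction of $v$ form two arcs of length $\pi/4$, one on each side of $r$. Each
arc contains a direction $\theta$ with $\ell(y,\theta)<\delta$. Let $c$ be the
union of the two corresponding rays, so that $\diam c\le2\delta$. The curve $c$
is the frontier in $F$ of a closed wedge $V\subset P_y$, and the closure of $V$
in $F\cup\pin F$ is a neighborhood of $v$.

Any $x\in V$ lies in some $S_i$. This set is connected and contains the point
$z_i\notin V$, so it meets $c$. Thus $\rho(x,c)\le\delta$, and therefore
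$\diam V\le4\delta$.

Since $(X,\rho)$ is complete, the inclusion $F\to X$ has a limit $\Psi(v)$ at
every $v\in\pin F$. The extended map $\Psi$ is continuous at $v$, because it
sends the interior of the above neighborhood into the closure of $V$ in $X$.
\end{proof}

Since $F$ is properly embedded, $\Psi(\pin F)$ is contained in $\si$, and by
compactness it is the whole limit set of $F$. The limit set is thus a
continuous image of a circle, and so it is locally connected.

\medskip

We recall what almost transversality means \cite{Mo96}. A \emph{dynamic blow up}
$\Phi$ of a pseudo-Anosov flow $\Phi_1$ is obtained by replacing some singular
orbits, possibly none, by finite unions of invariant annuli. There is a blow
down map $h\colon M\to M$, homotopic to the identity, which takes oriented
orbits of $\Phi$ to oriented orbits of $\Phi_1$. It restricts to a homeomorphism
from the complement of the annuli to the complement of those singular orbits. A
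foliation is \emph{almost transverse} to $\Phi_1$ if it is transverse to some
dynamic blow up of $\Phi_1$.

\begin{proof}[Proof of the main theorem]
Let $\fol$ be transverse to a dynamic blow up $\Phi$ of $\Phi_1$. We check the
hypotheses of theorem A.

As $\Phi_1$ has a singular orbit, its stable foliation splits open to a genuine
essential lamination. So $M$ is irreducible with infinite fundamental group
\cite{GO}. Gabai and Kazez \cite{GK} proved that a closed atoroidal
$3$-manifold containing a genuine lamination has negatively curved fundamental
group.

The flow $\Phi$ is quasigeodesic, as observed in \cite{FM}. Indeed, $h$ lifts to
a map of $\mi$ at bounded distance from the identity. By compactness of $M$,
this lift takes orbit segments of $\wwp$ of duration $1$ to orbit segments of
$\wwp_1$ whose durations lie between two positive constants. So the
quasigeodesic inequality passes from $\Phi_1$ to $\Phi$.

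To see that $\fol$ is Reebless we use transitivity, as in \cite{FLT}. Mosher
proved that a pseudo-Anosov flow on a closed atoroidal $3$-manifold has a dense
orbit \cite[Proposition 2.7]{Mo92}. The preimage of this orbit under $h$ is a
dense orbit of $\Phi$. If a torus leaf bounded a Reeb component, the dense orbit
would meet that torus in a dense set. But the torus separates $M$ and the flow
crosses it in only one direction, so no orbit meets it twice.

Theorem A now gives the continuous extension property, and with it the local
connectivity of the limit sets. Finally, foliations close to $\fol$ in the Hirsch
topology have tangent planes uniformly close to those of $\fol$. They are
therefore transverse to $\Phi$, and so almost transverse to $\Phi_1$.
\end{proof}

\section{General Reebless foliations}

Let $M$ be as in theorem A and let $\fol$ be any Reebless foliation of $M$. It
is a well known question whether $\fol$ has the continuous extension property
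\cite[Question 10.2]{Cal02}. Section 5 and the proof of theorem A use the flow
only through the conclusion of theorem B. Conversely, if a leaf $F$ extends
continuously, then the extension is uniformly continuous on the closed disc
$F\cup\pin F$, and that conclusion follows by covering the disc with finitely
many small convex sets. So a leaf extends continuously if and only if it is a
finite union of connected sets of arbitrarily small diameter. This condition
does not mention the circle at infinity of the leaf.

\medskip
\noindent
\textbf{Question.} Does the conclusion of theorem B hold for every Reebless
foliation of $M$, without assuming a transverse quasigeodesic flow?

\end{document}
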